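\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Proj}[1]{\mathbb{P}^{#1}}
\newcommand{\Trac}{\mathcal{T}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Int}{int}

\begin{document}
\title{The manifolds which admit complete projective connections}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{MSC 53B10, 53C05, 53C22}
\begin{abstract}
Kobayashi and Nagano asked in 1964 whether projective completeness forces compactness. We prove that every manifold of dimension three or more, compact or not, carries a complete normal projective connection, while the only connected surfaces which carry one are the sphere and the projective plane. The result on surfaces follows from a Bonnet--Myers theorem for path geometries, in which no metric is assumed.
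\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
This article determines what projective completeness says about the topology of a manifold. The unparameterized geodesics of a torsion-free affine connection determine a Cartan geometry modelled on projective space, the \emph{normal projective connection}. It is \emph{complete} if all of its constant vector fields have flows defined for all time. The condition looks very restrictive. Euclidean space and flat tori fail it, and the flat examples of dimension $n\ge2$ are covered by the sphere \cite{McKay}. Holomorphic examples are always flat \cite{McKayComplex}. Along each geodesic $\gamma$, completeness makes the solutions of
\begin{equation}\label{eqn:Hill}
y''+\frac{\Ric(\dot\gamma,\dot\gamma)}{n-1}\,y=0
\end{equation}
oscillate. For a complete Riemannian metric, this is what the proof of Myers's theorem needs to give compactness and finiteness of the fundamental group.

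Kobayashi \& Nagano \cite{KN} raised the question whether projective completeness always implies compactness. McKay \cite{McKay} recalls their question, and points out that a positive answer would give a Bonnet--Myers theorem for affine connections. The answer depends on the dimension.

\begin{theorem}\label{thm:main}
Every manifold of dimension at least three admits a complete normal projective connection. A connected surface admits one if and only if it is diffeomorphic to the sphere or to the real projective plane.
\end{theorem}

Each half has a stronger form. In higher dimensions we can choose the Ricci curvature, or the geodesics, up to a small error.

\begin{theorem}\label{thm:flexible}
Let $M$ be a manifold of dimension $n\ge3$.
\begin{enumerate}
\item For any complete Riemannian metric $g$ on $M$ and any $\epsilon>0$, there is a torsion-free connection, preserving the volume of $g$, with $|\Ric-(n-1)g|<\epsilon$, whose normal projective connection is complete.
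\item For any torsion-free connection $\nabla$ on $M$, there are torsion-free connections $\nabla_1,\nabla_2,\dots$, with positive definite Ricci curvature and complete normal projective connections, whose geodesics converge to those of $\nabla$. Precisely, if we parameterize geodesics by arc length in a suitable complete Riemannian metric, then the geodesic flows on the unit tangent bundle converge, uniformly on compact sets of times and initial conditions.
\end{enumerate}
\end{theorem}

On surfaces, the obstruction applies to any path geometry, i.e.\ any smooth family of unoriented curves with one curve tangent to each line of each tangent plane.

\begin{theorem}\label{thm:surface}
Suppose that a connected surface has a path geometry in which every geodesic ray contains a point conjugate to its initial point. Then the surface is diffeomorphic to the sphere or to the real projective plane.
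\end{theorem}

For a complete Riemannian or Finsler metric, theorem~\ref{thm:surface} follows at once from the Hopf--Rinow theorem. That theorem fails for affine connections, even for complete connections on the torus; see Howard \cite{Howard}. A related result is that of LeBrun \& Mason \cite{LM}, who reach the same conclusion for compact surfaces whose geodesics are all closed and embedded.

\begin{example}
McKay \cite{McKay} asks whether, in dimension greater than one, all geodesics can be open and elliptic, i.e.\ isomorphic to the universal cover of the projective line. We will find normal projective connections of this kind on $\R^n$ for all $n\ge3$ (corollary~\ref{cor:open}). We will also see that the Bonnet--Myers theorem for affine connections is true on surfaces and false in every higher dimension (section~\ref{sec:Myers}).
\end{example}

Some care is needed with the word \emph{complete}. The arguments of \cite{McKay} show that Zoll surfaces, and complete affine connections with enough positive Ricci curvature, have complete geodesics. Completeness of the remaining constant vector fields is then inferred from completeness of a spanning set of them. Erickson \& McKay \cite{EM}, following Clifton \cite{Clifton}, have shown that this inference is not valid for Cartan geometries in general. We do not use it. Our existence results give completeness of \emph{all} constant vector fields, and our obstruction on surfaces uses only completeness of geodesics.

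The proof of theorem~\ref{thm:flexible} has two parts. The first is a criterion for completeness (theorem~\ref{thm:criterion}), which compares the connection with the rolling of a Riemannian manifold on the unit sphere. Crofton's formula shows that we only need to compare them in an integral sense, along curves of bounded total curvature. The second part changes Ricci curvature at will by a perturbation which is small along all such curves. It uses high frequency waves, added one at a time in the manner of Nash \cite{Nash} and Gromov \cite{Gromov}. That such waves contribute to Ricci curvature through its quadratic term is familiar in general relativity; see Burnett \cite{Burnett}. We concentrate the amplitudes to make them small in $L^1$ but not in $L^2$, an idea borrowed from the intermittent convex integration of Buckmaster \& Vicol \cite{BV}. For flexibility of Ricci curvature in other settings, see Lohkamp \cite{Lohkamp} on Riemannian metrics, and Gasqui \cite{Gasqui} and Opozda \& Mikulski \cite{OM} on local analytic connections.

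To prove theorem~\ref{thm:surface}, we cut the trapped geodesics out of a large disk in the universal cover, so that what remains is locally convex. On what remains we build a Finsler metric with the given geodesics, by the integral geometric construction of Busemann, in the form due to \'Alvarez Paiva \& Berck \cite{AB}. Then we minimize length.

Manifolds are second countable and without boundary, and connections, metrics and tensors are $C^\infty$. Throughout, $n\ge2$.

\section{The flat example: orbits in projective space}
In the model $\Proj{n}$, the flow lines of constant vector fields project to orbits of one-parameter groups. A projective transformation can magnify a short piece of an orbit enormously, but cannot make it arbitrarily long.

\begin{lemma}\label{lemma:Crofton}
Let $A$ be an endomorphism of a real vector space $V$ of dimension $N\ge2$. There is a number $\tau>0$ so that, for every inner product on $V$, every nonzero $v\in V$ and every compact interval $I$ of length at most $\tau$, the curve
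\[
t\in I\mapsto \frac{e^{tA}v}{|e^{tA}v|}
\]
has length at most $\pi(N-1)$.
\end{lemma}
\begin{proof}
Let $\lambda^N+\sum_{j<N}a_j\lambda^j$ be the characteristic polynomial of $A$, and choose $\tau$ with $\sum|a_j|\tau^{N-j}<1$. For $\xi\in V^*$, the function $f(t)=\xi(e^{tA}v)$ solves $f^{(N)}=-\sum a_jf^{(j)}$. We apply the classical argument of de la Vall\'ee Poussin. If $f$ has $N$ zeros in $I$, then by Rolle's theorem each $f^{(j)}$ with $j<N$ has a zero in $I$, so that
\[
\max_I|f^{(j)}|\le\tau^{N-j}\max_I|f^{(N)}|.
\]
The differential equation then forces $f^{(N)}=0$ on $I$, and hence $f=0$ on $I$. This occurs only for $\xi$ in a proper subspace of $V^*$. So almost every linear hyperplane meets our curve at most $N-1$ times. By Crofton's formula, the length of a curve on the unit sphere is $\pi$ times its average number of intersections with a linear hyperplane.
\end{proof}

\section{Normal projective connections and their flow lines}
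Let $e_0,\dots,e_n$ be the standard basis of $\R^{n+1}$, let $G=\mathbb{P}\GL(n+1,\R)$, with Lie algebra $\mathfrak g=\mathfrak{sl}(n+1,\R)$, and let $G_0\subset G$ be the stabilizer of $[e_0]$, with Lie algebra $\mathfrak g_0$. We identify $G_0$ with the closed subgroup of $\GL(n+1,\R)$ of matrices of determinant $\pm1$ which take $e_0$ to a positive multiple of itself.

\begin{definition}
A \emph{projective connection} on an $n$-manifold $M$ is a principal $G_0$-bundle $E\to M$ with a Cartan connection $\Omega$: an equivariant $\mathfrak g$-valued 1-form which is an isomorphism on each tangent space and is the Maurer--Cartan form on each fiber. Each $A\in\mathfrak g$ gives a \emph{constant vector field} $\vec A$ on $E$, with $\Omega(\vec A)=A$. The projective connection is \emph{complete} if every $\vec A$ is complete. It \emph{has complete geodesics} if $\vec A$ is complete for the matrix $A$ with $Ae_0=e_1$ and $Ae_1=\dots=Ae_n=0$.
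\end{definition}

A torsion-free affine connection $\nabla$ determines a \emph{normal} projective connection, which depends only on its unparameterized geodesics, and all normal projective connections arise in this way \cite{KN}. Call $\nabla$ \emph{equiaffine} if it preserves a positive density. Replacing $\nabla_vw$ by $\nabla_vw+\Upsilon(v)w+\Upsilon(w)v$, for a suitable 1-form $\Upsilon$, makes $\nabla$ equiaffine and keeps its unparameterized geodesics. The Ricci tensor $\Ric(v,w)=\tr(u\mapsto R(u,v)w)$ is then symmetric. Let
\[
P=\frac{\Ric}{n-1},
\]
so that $P$ is the metric when $M$ is the unit sphere.

The \emph{tractor bundle} is $\Trac=E\times_{G_0}\R^{n+1}$. Each $e\in E$ is a frame $e:\R^{n+1}\to\Trac_x$, and $E$ is a closed subset of the frame bundle of $\Trac$. There is a linear connection $\nabla^{\Trac}$ on $\Trac$, given along any curve $e(t)$ in $E$ by
\begin{equation}\label{eqn:frame}
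\nabla^{\Trac}_t(ef)=e\bigl(\dot f+\Omega(\dot e)f\bigr),\qquad f(t)\in\R^{n+1}.
\end{equation}
We use the following standard description; see Bailey, Eastwood \& Gover \cite{BEG} and \v{C}ap \& Slov\'ak \cite{CS}. For the normal projective connection of an equiaffine $\nabla$, there is an isomorphism $\Trac=\R\oplus TM$ under which
\begin{equation}\label{eqn:tractor}
\nabla^{\Trac}_v(r,w)=\bigl(dr(v)-P(v,w),\ \nabla_vw+rv\bigr),
\end{equation}
and $E$ consists of the frames $e$ of unit volume for which $ee_0$ is a positive multiple of
\[
X=(1,0).
\]

If $e(t)$ is a flow line of $\vec A$, over a curve $c(t)$ in $M$, then by \eqref{eqn:frame}
\begin{equation}\label{eqn:parallel}
\Phi(t)=e(t)\exp(-tA)
\end{equation}
is a parallel frame of $\Trac$ along $c$. If $A\in\mathfrak g_0$ then $\vec A$ is vertical and complete. Otherwise $c$ is immersed.

\begin{lemma}\label{lemma:extend}
Let $e(t)$, $0\le t<t_+<\infty$, be a flow line of $\vec A$. If its projection $c$ has finite length in some complete Riemannian metric, then the flow line extends beyond $t_+$.
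\end{lemma}
\begin{proof}
The curve $c$ converges to a point of $M$. Trivialize $\Trac$ near that point. As $c$ has finite length, Gronwall's inequality bounds $\Phi(t)$ and $\Phi(t)^{-1}$. By \eqref{eqn:parallel}, $e(t)$ and $e(t)^{-1}$ are bounded too, so $e(t)$ stays in a compact subset of $E$.
\end{proof}

\section{A criterion for completeness}
Let $g$ be a Riemannian metric on $M$, with Levi-Civita connection $D$. Write $|S|$ for the pointwise operator norm of a tensor $S$, viewed as a multilinear map.

\begin{definition}
The \emph{size} of a compact immersed arc $c$, with arc length $s$ and geodesic curvature $\kappa=|D_s\dot c|$, is $\int_c(1+\kappa)\,ds$. For a tensor $S$, let
\[
\|S\|=\sup\Bigl\{\int_c|S|\,ds : c\text{ has size at most }1\Bigr\}.
\]
\end{definition}
This quantity is subadditive, also for locally finite sums, and $\|S\|\le\sup|S|$. Cutting an arc of size $\sigma$ into pieces gives
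\begin{equation}\label{eqn:cut}
\int_c|S|\,ds\le\lceil\sigma\rceil\,\|S\|.
\end{equation}

\begin{theorem}\label{thm:criterion}
Let $\nabla$ be an equiaffine torsion-free connection on an $n$-manifold. Suppose that some complete Riemannian metric $g$ satisfies
\[
\|\nabla-D\|+\|P-g\|\le\frac1{50n^2}.
\]
Then the normal projective connection of $\nabla$ is complete.
\end{theorem}
\begin{proof}
Give $\Trac=\R\oplus TM$ the metric $r^2+g(w,w)$, which is preserved by the connection
\[
\nabla^0_v(r,w)=\bigl(dr(v)-g(v,w),\ D_vw+rv\bigr).
\]
Then $\nabla^{\Trac}_v=\nabla^0_v+B_v$, where $|B_v|\le b|v|$ and $b=|\nabla-D|+|P-g|$.

Suppose that $\vec A$ is incomplete. Then $A\notin\mathfrak g_0$, so $e_0\wedge Ae_0\ne0$. After perhaps changing the sign of $A$, some flow line $e(t)$, $0\le t<t_+<\infty$, does not extend. Choose $\tau$ so that lemma~\ref{lemma:Crofton} applies to the actions of $A$ on both $\R^{n+1}$ and $\Lambda^2\R^{n+1}$. Starting the flow line later, we can assume that $t_+\le\tau$. Its projection has infinite length by lemma~\ref{lemma:extend}, so has an initial arc $c$ of size exactly $5n^2$. By \eqref{eqn:cut},
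\[
\beta:=\int_cb\,ds\le\frac1{10}.
\]

Trivialize $\Trac$ along $c$ by a $\nabla^0$-parallel orthonormal frame, and use primes for derivatives in arc length. Let $Y=(0,c')$. Then
\[
X'=Y,\qquad (X\wedge Y)'=X\wedge(0,D_sc').
\]
So $X$ and $X\wedge Y$ are curves of unit vectors, with speeds $1$ and $\kappa$. Their lengths add up to the size of $c$, which is $5n^2$.

We now bound these lengths from above. The vector $ee_0$ is a nonzero multiple of $X$. Differentiating it by \eqref{eqn:frame} and \eqref{eqn:tractor}, we see that $ee_0\wedge eAe_0$ is a nonzero multiple of $X\wedge Y$. In our trivialization the parallel frame \eqref{eqn:parallel} is $\Phi=U\Phi(0)$, where $U'=-B_{c'}U$ and $U(0)=1$. Therefore $X$ is proportional to $Uz_1$ and $X\wedge Y$ to $(\Lambda^2U)z_2$, where $z_1$ and $z_2$ are the unit vectors in the directions of
\[
\Phi(0)\exp(tA)e_0,\qquad \Lambda^2\bigl(\Phi(0)\exp(tA)\bigr)(e_0\wedge Ae_0).
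\]
We have no control on $\Phi(0)$, but lemma~\ref{lemma:Crofton} holds for every inner product. So $z_1$ and $z_2$ have total length at most
\[
\pi n+\pi\left(\binom{n+1}2-1\right)\le\pi n^2.
\]
For $j=1,2$, the map $U_j=\Lambda^jU$ satisfies $|U_j'U_j^{-1}|\le jb$, and so $|U_j^{\pm1}|\le e^{j\beta}$. The unit vector in the direction of $U_jz_j$ thus has speed at most
\[
\frac{|(U_jz_j)'|}{|U_jz_j|}\le jb+e^{2j\beta}|z_j'|.
\]
Integrating and adding,
\[
5n^2\le3\beta+e^{4\beta}\pi n^2\le0.3+4.7\,n^2,
\]
which is false for $n\ge2$.
\end{proof}

\begin{example}
Taking $\nabla=D$, every complete Riemannian metric with $|P-g|\le1/(50n^2)$ has complete normal projective connection.
\end{example}

\begin{remark}
The connection $\nabla^0$ describes rolling $M$ on the unit sphere. It is itself a projective connection, complete whenever $g$ is, by the same proof with $B=0$. It is normal only when $\Ric(D)=(n-1)g$. This is why the question of compactness is a question about \emph{normal} projective connections.
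\end{remark}

\section{Changing the Ricci curvature}
A \emph{perturbation} is a tensor $S^i_{jk}$ with $S^i_{jk}=S^i_{kj}$ and $S^i_{ik}=0$. Adding a perturbation to a torsion-free connection $\nabla$ keeps it torsion-free, and does not change the induced connection on densities. The Ricci tensor becomes
\begin{equation}\label{eqn:Ricci}
\Ric(\nabla+S)_{jk}=\Ric(\nabla)_{jk}+\nabla_iS^i_{jk}+Q(S)_{jk},\qquad Q(S)_{jk}=-S^i_{jl}S^l_{ik}.
\end{equation}
Writing $S_v=S(v,\cdot)$, we have $Q(S)(v,v)=-\tr(S_v^2)$. In coordinates, $\nabla_iS^i_{jk}$ is $\partial_iS^i_{jk}$ plus terms which are linear in $S$ and contain no derivatives of $S$. This section proves:

\begin{proposition}\label{prop:Ricci}
Let $(M,g)$ be a Riemannian manifold of dimension $n\ge3$, $\nabla$ a torsion-free connection, $H$ a symmetric covariant 2-tensor, and $\epsilon>0$. There is a perturbation $S$ with
\[
\|S\|<\epsilon,\qquad\sup|\Ric(\nabla+S)-\Ric(\nabla)-H|<\epsilon.
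\]
\end{proposition}

In the lemmas below we work in a coordinate chart $x^1,\dots,x^n$, and $O(1/\lambda)$ denotes a term uniformly bounded by a constant times $1/\lambda$ as $\lambda\to\infty$. The first lemma removes rapidly oscillating errors.

\begin{lemma}\label{lemma:corrector}
Let $R_{jk}(x,y)$ be smooth and symmetric in $j,k$, for $x$ in the chart and $y\in\R^n/\Z^n$. Suppose that $R$ has mean zero in $y$, and vanishes for $x$ outside a compact set $K$. There are perturbations $T_\lambda$, supported in $K$, with
\[
T_\lambda=O(1/\lambda),\qquad\partial_i(T_\lambda)^i_{jk}=R_{jk}(x,\lambda x)+O(1/\lambda).
\]
\end{lemma}
\begin{proof}
For each covector $\xi\ne0$ there is a linear map $t_\xi$, from symmetric matrices to constant perturbations, of norm at most $C_n/|\xi|$, so that $t=t_\xi h$ solves $\xi_it^i_{jk}=h_{jk}$. Indeed, after rotating and rescaling we can assume that $\xi=dx^1$. Then take $t^1_{jk}=h_{jk}$ and $t^2_{2k}=t^2_{k2}=-h_{1k}$, with all other components zero.

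Expand $R=\sum_{\xi\in\Z^n\setminus0}R_\xi(x)e^{2\pi\sqrt{-1}\,\xi\cdot y}$, and let
\[
T(x,y)=\operatorname{Re}\sum_{\xi\ne0}\frac{t_\xi R_\xi(x)}{2\pi\sqrt{-1}}\,e^{2\pi\sqrt{-1}\,\xi\cdot y}.
\]
The coefficients and their $x$-derivatives decay rapidly, so $T$ is smooth, and $\partial T^i_{jk}/\partial y^i=R_{jk}$. Take $T_\lambda(x)=\lambda^{-1}T(x,\lambda x)$.
\end{proof}

\begin{lemma}\label{lemma:wave}
Let $n\ge3$, let $\nabla$ be torsion-free, and let $a$ be a smooth function with compact support in the chart. For either choice of sign there are perturbations $S_\lambda$, supported in the support of $a$, with Euclidean norm at most $2|a|+O(1/\lambda)$, so that
\[
\Ric(\nabla+S_\lambda)=\Ric(\nabla)\pm a^2(dx^1)^2+O(1/\lambda).
\]
\end{lemma}
\begin{proof}
Define $J$ by $J\partial_2=\partial_3$, $J\partial_3=\mp\partial_2$, and $J\partial_j=0$ for all other $j$. So $\tr J=0$, $\tr J^2=\mp2$ and $dx^1\circ J=0$. Let
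\[
W(v,w)=v^1Jw+w^1Jv.
\]
Then $W_v=v^1J+Jv\otimes dx^1$ has $\tr W_v=0$ and $\tr(W_v^2)=\mp2(v^1)^2$. Thus $W$ is a perturbation of Euclidean norm at most $2$, with $W^1_{jk}=0$ and $Q(W)=\pm2(dx^1)^2$.

Let $W_\lambda=a\cos(2\pi\lambda x^1)W$. Because $W^1_{jk}=0$,
\begin{align*}
\partial_i(W_\lambda)^i_{jk}&=\cos(2\pi\lambda x^1)\,(\partial_ia)W^i_{jk},\\
Q(W_\lambda)&=\pm a^2\bigl(1+\cos(4\pi\lambda x^1)\bigr)(dx^1)^2.
\end{align*}
By \eqref{eqn:Ricci},
\[
\Ric(\nabla+W_\lambda)=\Ric(\nabla)\pm a^2(dx^1)^2+R(x,\lambda x),
\]
where $R(x,y)=R_1(x)\cos(2\pi y^1)+R_2(x)\cos(4\pi y^1)$, and $R_1,R_2$ are symmetric tensors, independent of $\lambda$ and supported in the support of $a$. Take $T_\lambda$ from lemma~\ref{lemma:corrector}, and let $S_\lambda=W_\lambda-T_\lambda$. The divergence of $T_\lambda$ cancels $R(x,\lambda x)$ up to $O(1/\lambda)$. As $W_\lambda$ is bounded, the other terms of \eqref{eqn:Ricci} which contain $T_\lambda$ are $O(1/\lambda)$.
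\end{proof}

\begin{remark}
Only this lemma needs $n\ge3$. On a surface, a perturbation with $W^1_{jk}=0$ has no component other than $W^2_{11}$, so $Q(W)=0$.
\end{remark}

The gain in Ricci curvature is quadratic in the amplitude $a$, while $\|S_\lambda\|$ is bounded linearly in it. So we will concentrate the amplitude on a thin set. No straight line should spend much time in that set, and we arrange this by using thin spherical shells.

\begin{lemma}\label{lemma:shells}
For each $\delta>0$ there is a smooth function $\rho\ge0$ on $\R^n/\Z^n$ with $\int\rho^2=1$, whose integral along every line segment of length one is at most $\delta$.
\end{lemma}
\begin{proof}
Fix a smooth $\chi\ge0$, supported in the ball $|y|<1/2$, with $\int\chi^2=1$. Take a smooth function $h\ge0$ on $\R/\Z$ with $\int h^2=1$, and with mean $\bar h$ so small that $2^{n+2}\bar h\max\chi\le\delta$. For $\mu>0$, let $\rho_\mu$ be the periodic extension of $\chi(y)h(\mu|y|^2)$ from the unit cube centered at the origin. Polar coordinates and the Riemann--Lebesgue lemma show that $\int\rho_\mu^2\to1$ as $\mu\to\infty$.

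Along a line at distance $d$ from the origin, $|y|^2=s^2+d^2$ for an arc length parameter $s$. Fresnel integrals are bounded, so
\[
\Bigl|\int_{-1/2}^{1/2}e^{2\pi\sqrt{-1}\,k\mu s^2}\,ds\Bigr|\le\frac{C}{\sqrt{|k|\mu}},\qquad k\ne0.
\]
Expanding $h$ in a Fourier series, we find
\[
\int_{-1/2}^{1/2}h(\mu s^2+\mu d^2)\,ds=\bar h+O(\mu^{-1/2}),
\]
uniformly in $d$. For large $\mu$, the integral of $\chi(y)h(\mu|y|^2)$ along any line is therefore at most $2\bar h\max\chi$. A segment of length one meets the interiors of at most $2^n$ of the integer translates of the cube, so $\rho_\mu$ has integral at most $\delta/2$ along it. Take $\rho=\rho_\mu/(\int\rho_\mu^2)^{1/2}$ with $\mu$ large.
\end{proof}

\begin{lemma}\label{lemma:thin}
Let $a$ be a smooth function with compact support in a chart of $(M,g)$. There is a constant $C$ so that, for any $\delta$ and $\rho$ as in lemma~\ref{lemma:shells},
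\[
\limsup_{\lambda\to\infty}\|a(x)\rho(\lambda x)\|\le C\delta.
\]
\end{lemma}
\begin{proof}
Choose $r>0$ so that the closed $r$-neighborhood $K$ of the support of $a$ is a compact subset of the chart. Cut any arc of size at most one into at most $\lceil1/r\rceil$ arcs of length at most $r$. Those which meet the support of $a$ lie in $K$. On $K$, the metric $g$ is comparable to the Euclidean metric, and the Euclidean curvature of a curve is at most a constant times $1+\kappa$. So it is enough to bound the Euclidean integral of $\rho(\lambda x)$ along an arc $c$ whose Euclidean length and Euclidean total curvature are at most some fixed $C_1$.

The dilated arc $\lambda c$ has length at most $\lambda C_1$ and total curvature at most $C_1$. Cut it into at most $\lambda C_1+1$ arcs of length at most one, with total curvatures $\tau_j$. Parameterized by arc length, the $j$-th arc stays within $\tau_j$ of the corresponding point on its initial tangent line. The integral of $\rho$ along it is thus at most $\delta+\tau_j\max|d\rho|$. Adding, and undoing the dilation,
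\[
\int_c\rho(\lambda x)\,ds\le C_1\delta+\frac{\delta+C_1\max|d\rho|}{\lambda}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of proposition~\ref{prop:Ricci}]
Call $H$ \emph{primitive} if $H=\pm a^2(dx^1)^2$ in some chart, with $a$ smooth and compactly supported in that chart. We first treat this case, with $S$ supported in the support of $a$. Take $\rho$ from lemma~\ref{lemma:shells}, let $a_\lambda(x)=a(x)\rho(\lambda x)$, and write
\[
H=\pm a_\lambda^2(dx^1)^2+R(x,\lambda x),\qquad R(x,y)=\pm a(x)^2\bigl(1-\rho(y)^2\bigr)(dx^1)^2.
\]
Since $R$ has mean zero in $y$, lemma~\ref{lemma:corrector} and \eqref{eqn:Ricci} give $T_\lambda=O(1/\lambda)$ with
\[
\Ric(\nabla+T_\lambda)=\Ric(\nabla)+R(x,\lambda x)+O(1/\lambda).
\]
Choose first $\delta$ small and then $\lambda$ large. By lemma~\ref{lemma:thin}, this makes $\|a_\lambda\|$, $\|T_\lambda\|$ and the last error term as small as we wish. Now fix $\lambda$, and apply lemma~\ref{lemma:wave} to the connection $\nabla+T_\lambda$ and the amplitude $a_\lambda$, with a new frequency $\lambda'$. We get a perturbation $S'$ which adds $\pm a_\lambda^2(dx^1)^2+O(1/\lambda')$ to the Ricci tensor, and
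\[
\|S'\|\le C'\|a_\lambda\|+O(1/\lambda').
\]
Here $C'$ only compares $g$ with the Euclidean metric on the support of $a$. For large $\lambda'$, $S=T_\lambda+S'$ is as required.

Any $H$ is a sum of primitive tensors $H_1,H_2,\dots$ with locally finite supports. To see this, write $1=\sum\varphi_\alpha^2$, where the smooth functions $\varphi_\alpha$ have locally finite compact supports, each inside a chart. In such a chart, $H=\sum f_\ell\,(d\ell)^2$, where $\ell$ runs over the functions $x^j$ and $x^j+x^k$, $j<k$. Each $\ell$ is the first coordinate of a chart, and
\[
\varphi_\alpha^2f_\ell=\Bigl(\varphi_\alpha\frac{f_\ell+1}2\Bigr)^2-\Bigl(\varphi_\alpha\frac{f_\ell-1}2\Bigr)^2.
\]
Construct $S_\nu$ inductively, by applying the primitive case to the connection $\nabla+S_1+\dots+S_{\nu-1}$, the tensor $H_\nu$ and the tolerance $2^{-\nu-1}\epsilon$. The sum $S=\sum S_\nu$ is locally finite, hence smooth, and satisfies both estimates.
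\end{proof}

\section{Normal projective connections in dimension three or more}
\begin{proof}[Proof of theorem~\ref{thm:flexible}]
(1) Apply proposition~\ref{prop:Ricci} to $D$ and $H=(n-1)g-\Ric(D)$. The connection $D+S$ preserves the volume of $g$, and $\|S\|$ and $\sup|P-g|$ are as small as we wish. Theorem~\ref{thm:criterion} gives completeness.

(2) We can assume that $\nabla$ is equiaffine. Take any complete metric $g_0$, with Levi-Civita connection $D_0$. For a smooth function $0<u\le1$, the metric $g=u^{-2}g_0$ is complete. The formula for conformal change of the Levi-Civita connection gives
\[
|\nabla-D|_g\le u|\nabla-D_0|_{g_0}+3|du|_{g_0}.
\]
Take $u=\sum c_\alpha\varphi_\alpha$, for a locally finite partition of unity $\varphi_\alpha$ with compact supports, and positive constants $c_\alpha$ so small that $u\le1$ and the right hand side is at most $1/(100n^2)$. By proposition~\ref{prop:Ricci} there are equiaffine connections $\nabla_k=\nabla+S_k$ with
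\[
\|S_k\|\to0,\qquad\sup|\Ric(\nabla_k)-(n-1)g|\to0,
\]
measured by $g$. For large $k$ they have positive definite Ricci curvature and satisfy the hypothesis of theorem~\ref{thm:criterion}.

A geodesic $c$ of $\nabla_k$, parameterized by $g$-arc length, solves
\begin{equation}\label{eqn:geodesic}
D_s\dot c=-\bigl((\nabla-D)(\dot c,\dot c)+S_k(\dot c,\dot c)\bigr)^\perp,
\end{equation}
where $\perp$ denotes the component perpendicular to $\dot c$. So $\kappa\le1+|S_k|$. If $c$ has length $\ell$ and size $\sigma$, then $\sigma\le2\ell+(\sigma+1)\|S_k\|$ by \eqref{eqn:cut}. Once $\|S_k\|\le1/2$, we get $\sigma\le4\ell+1$ and
\[
\int_c|S_k|\,ds\le(4\ell+2)\|S_k\|.
\]
Thus $\dot c$ solves the equation of the geodesic flow of $\nabla$ up to an error which tends to zero in $L^1$, uniformly for bounded $\ell$. Curves of bounded length starting in a compact set stay in a compact set, so Gronwall's inequality gives the convergence of the flows.
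\end{proof}

\begin{remark}
We can arrange strict inequality in theorem~\ref{thm:criterion}. The examples then remain complete under all perturbations which are small enough in the fine $C^1$ topology.
\end{remark}

\begin{corollary}\label{cor:open}
For $n\ge3$ there is a complete normal projective connection on $\R^n$ whose geodesics are all properly embedded lines. In particular, all of its geodesics are open and elliptic.
\end{corollary}
\begin{proof}
Let $g$ be the hyperbolic metric, and take $D+S$ as in part (1) above, with $\|S\|\le1/9$. Let $c$ be a geodesic of $D+S$ with unit $g$-speed, so that $\kappa\le|S|$. The total curvature $\tau$ of any piece of $c$ of length one satisfies $\tau\le(2+\tau)/9$ by \eqref{eqn:cut}, so $\tau\le1/4$.

Take a Busemann function $f$ with $df(\dot c(0))=1$. It has $|df|=1$ and Hessian $g-df^2$. So $u=(f\circ c)'$ satisfies $|u|\le1$ and $u'\ge1-u^2-\kappa$. In particular $u$ drops by at most $1/4$ within any unit interval, and $u\ge3/4$ on $[0,1]$. Suppose that $u(s)\ge1/4$. Then $u\ge0$ on $[s,s+1]$. Moreover $u\ge1/2$ somewhere on this interval, since otherwise $u'\ge3/4-\kappa$ there, giving $u(s+1)\ge3/4$. Hence $u(s+1)\ge1/4$. By induction $u\ge1/4$ on $[0,\infty)$, so $c(s)$ is at distance at least $s/4$ from $c(0)$. The initial point was arbitrary, so $c$ is a proper embedding. Finally, a complete projective connection on an open curve is that of the universal cover of $\Proj1$; see \cite{McKay}.
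\end{proof}

\section{Jacobi vector fields on surfaces}
\begin{definition}
A \emph{path geometry} on a surface $M$ is a smooth foliation of $\Proj{}TM$ whose leaves are tangent lifts of immersed curves in $M$, called \emph{geodesics}. A geodesic is \emph{entire} if it is extended as far as possible in both directions. A \emph{ray} is a geodesic extended as far as possible in one direction from an initial point. Closed geodesics are traversed infinitely often.
\end{definition}

Take immersed coordinates $(t,w)$ along a compact piece of a geodesic, in which it is the axis $w=0$. The nearby geodesics are the solutions of an equation $w''=f(t,w,w')$ with $f(t,0,0)=0$. The solutions of the linearized equation are sections of the normal bundle, called \emph{Jacobi vector fields}. They form a two dimensional vector space. The nonzero ones have simple zeros, and obey Sturm's separation theorem. Two distinct parameter values are \emph{conjugate} if some nonzero Jacobi vector field vanishes at both.

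\begin{definition}
A path geometry is \emph{focusing} if every ray contains a point conjugate to its initial point.
\end{definition}

Along an affinely parameterized geodesic $\gamma$ of a torsion-free connection on a surface, the endomorphism $R(\cdot,\dot\gamma)\dot\gamma$ kills $\dot\gamma$ and has trace $\Ric(\dot\gamma,\dot\gamma)$. So in a parallel trivialization of the normal bundle, the Jacobi vector fields are the solutions of \eqref{eqn:Hill} with $n=2$.

\begin{lemma}\label{lemma:focusing}
If a normal projective connection on a surface has complete geodesics, then its path geometry is focusing.
\end{lemma}
\begin{proof}
Take an equiaffine connection inducing it, and a ray $\gamma(s)$, $0\le s<s_+$, with affine parameter $s$. Let $Y=(0,\dot\gamma)$. By \eqref{eqn:tractor},
\[
\nabla^{\Trac}_sX=Y,\qquad\nabla^{\Trac}_sY=-P(\dot\gamma,\dot\gamma)X.
\]
So $X$ and $Y$ span a parallel plane. Identify that plane with $\R^2$ by parallel transport. The components of $X(s)$ are then independent solutions of \eqref{eqn:Hill}, and the direction of $X(s)$ turns monotonically.

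Given $s_0$ and a real number $r$, choose $e\in E$ over $\gamma(s_0)$ with $ee_0=X(s_0)$ and $ee_1=Y(s_0)+rX(s_0)$. Let $A$ be the matrix in the definition of complete geodesics. The flow line of $\vec A$ through $e$ projects into $\gamma$, moving forward. By \eqref{eqn:parallel}, at time $t$ it reaches a point at which $X$ has the direction of
\[
(1+tr)X(s_0)+tY(s_0).
\]
As $t>0$ and $r$ are arbitrary, these directions fill an open half plane. So after any $s_0$ the direction of $X$ turns through an angle of at least $\pi$, and its total angle is infinite. Hence every solution of \eqref{eqn:Hill} has infinitely many zeros along the ray.
\end{proof}

Until the end of section~\ref{sec:surfaces} we work with a path geometry on $\R^2$. Lengths and distances are Euclidean unless we say otherwise. Parameterized by arc length, the geodesics are the projections of the flow lines of a vector field
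\[
V=\cos\theta\,\partial_x+\sin\theta\,\partial_y+k(x,y,\theta)\,\partial_\theta,\qquad k(x,y,\theta+\pi)=-k(x,y,\theta),
\]
on the unit tangent bundle $\R^2\times S^1$. The symmetry of $k$ says that a reversed geodesic is a geodesic. The flow $\phi_t$ of $V$ exists for all time, since the geodesics have unit speed.

\begin{lemma}\label{lemma:near}
Suppose that the path geometry is focusing.
\begin{enumerate}
\item For each compact set there is a number $\ell$ so that every ray starting in that set reaches a conjugate point at arc length less than $\ell$.
\item For each entire geodesic $\gamma$ there is a number $R$ with the following property. Given $\epsilon>0$, every unit vector close enough to $\dot\gamma(0)$ is tangent to a geodesic segment of length at most $R$, which has both ends on $\gamma$ and lies within $\epsilon$ of $\gamma$.
\item For each entire geodesic $\gamma$, the unit vectors whose entire geodesics meet $\gamma$ form an open set.
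\end{enumerate}
\end{lemma}
\begin{proof}
(1) Conjugate points are simple zeros, so they persist when we vary the ray slightly. Apply compactness.

(2) Pass from each conjugate point to a later one, and do the same in the reverse direction. We obtain a nonzero Jacobi vector field whose zeros are unbounded in both directions. By Sturm's theorem there is an $r>1$ so that every nonzero Jacobi vector field takes both signs on $[-r,-1]$ and on $[1,r]$. In normal coordinates along $\gamma|_{[-r,r]}$, write $w_a(t)$ for the geodesic, and $j_a(t)$ for the Jacobi vector field, whose value and derivative at $t=0$ are given by $a\in\R^2$. Then $w_a=j_a+O(|a|^2)$. By compactness of the circle $|a|=1$, there is a constant $c>0$ so that $\max j_a\ge c|a|$ and $\min j_a\le-c|a|$ on each of the two intervals. So for small $a$, $w_a$ has a zero in each of them. Take the segment between these zeros, and $R=4r$.

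(3) A transverse intersection with $\gamma$ persists. A geodesic tangent to $\gamma$ is $\gamma$ itself, up to translation and reversal of the parameter, and then (2) applies.
\end{proof}

\section{Trapped geodesics}
An entire geodesic which stays in a compact set may prevent us from finding a Finsler metric with the given geodesics there. We show first that nothing else can, and then how to enclose such geodesics in barriers.

The next lemma adapts the construction of \'Alvarez Paiva \& Berck \cite{AB}, who assume that the geodesics form a manifold. In place of a measure on that manifold we use a solution of a transport equation. Its solvability in the absence of trapped orbits is well known; see Duistermaat \& H\"ormander \cite{DH}.

\begin{lemma}\label{lemma:Finsler}
If a compact set $K\subset\R^2$ contains no entire geodesic, then some neighborhood of $K$ has a smooth, reversible, strongly convex Finsler metric whose unparameterized geodesics are those of the path geometry.
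\end{lemma}
\begin{proof}
Some compact neighborhood $K'$ of $K$ contains no entire geodesic, as otherwise a limit of entire geodesics would lie in $K$. Nor does $K'$ contain a ray, since the $\omega$-limit set of the ray would contain an entire geodesic. Take a smooth $\psi\ge0$ on $\R^2\times S^1$ which vanishes exactly on $K'\times S^1$. By compactness there are $t_0,\delta>0$ with $\int_0^{t_0}\psi(\phi_sz)\,ds\ge\delta$ for all $z\in K'\times S^1$. Take a smooth function $\chi$ with $\chi(0)=1$ and $\chi=0$ on $[\delta,\infty)$. Over the interior of $K'$, let
\[
u(z)=\int_0^\infty k_\theta(\phi_tz)\,\chi\Bigl(\int_0^t\psi(\phi_sz)\,ds\Bigr)\,dt.
\]
The integrand vanishes for $t\ge t_0$, so $u$ is smooth. As $\psi$ vanishes near $z$, we have $u(\phi_rz)=u(z)-\int_0^rk_\theta(\phi_tz)\,dt$ for small $r$. Therefore $Vu=-k_\theta$, and $\mu=e^u$ solves
\begin{equation}\label{eqn:transport}
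\cos\theta\,\mu_x+\sin\theta\,\mu_y+(k\mu)_\theta=0.
\end{equation}
So does $\mu(x,y,\theta+\pi)$. Adding the two, we can assume that $\mu$ is a positive solution with period $\pi$ in $\theta$.

Let $\eta_\varphi=\cos\varphi\,dy-\sin\varphi\,dx$, and define
\[
\mathcal F(v)=\frac14\int_0^{2\pi}|\eta_\varphi(v)|\,\mu(x,y,\varphi)\,d\varphi.
\]
On the unit vector with angle $\theta$, its value is
\[
f(\theta)=\frac12\int_{\theta-\pi}^{\theta}\sin(\theta-\varphi)\,\mu(x,y,\varphi)\,d\varphi.
\]
This is smooth and positive, and $f+f_{\theta\theta}=\mu>0$. So $\mathcal F$ is a reversible, strongly convex Finsler metric. Its Hilbert form $(\partial\mathcal F/\partial v^i)\,dx^i$ is
\[
\alpha=\frac12\int_{\theta-\pi}^{\theta}\eta_\varphi\,\mu(x,y,\varphi)\,d\varphi.
\]
Using \eqref{eqn:transport}, and the fact that $k\mu$ changes sign when $\theta$ changes by $\pi$,
\begin{align*}
d\alpha&=\mu\,d\theta\wedge\eta_\theta+\frac12\Bigl(\int_{\theta-\pi}^\theta(\cos\varphi\,\mu_x+\sin\varphi\,\mu_y)\,d\varphi\Bigr)dx\wedge dy\\
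&=\mu\,(d\theta\wedge\eta_\theta-k\,dx\wedge dy).
\end{align*}
The kernel of this 2-form is spanned by $V$. The geodesics of a Finsler metric are the projections of the curves tangent to the kernel of $d\alpha$.
\end{proof}

\begin{definition}
A \emph{barrier} is a closed set $Z\subset\R^2$, each point of which is the midpoint of a geodesic segment of positive length contained in $Z$.
\end{definition}
The empty set is a barrier, as is any finite union of barriers.

\begin{lemma}\label{lemma:cross}
Suppose that a geodesic segment $c:[0,1]\to\R^2$ starts outside a barrier $Z$, and meets $Z$ at some time less than $1$. Then every path uniformly close to $c$ meets $Z$.
\end{lemma}
\begin{proof}
Let $t\in(0,1)$ be the first time at which $c$ meets $Z$, and take a short segment in $Z$ with midpoint $c(t)$. If it were tangent to $c$, it would coincide with $c$ near time $t$, and $c$ would have met $Z$ earlier. So $c$ crosses it transversely, and every nearby path has to meet it.
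\end{proof}

\begin{lemma}\label{lemma:thicken}
Suppose that the path geometry is focusing. Let $F$ be a compact union of entire geodesics, and $\epsilon>0$. There is a compact barrier which contains $F$ in its interior and lies within $\epsilon$ of $F$.
\end{lemma}
\begin{proof}
Let $Z_R$ be the union of all geodesic segments of length at most $R$, including single points, which have both ends in $F$ and lie in the closed $\epsilon$-neighborhood of $F$. It is compact, by continuity of the flow. Each of its points is either interior to one of those segments, or lies on an entire geodesic in $F$. So $Z_R$ is a barrier. By lemma~\ref{lemma:near}(2), the interiors of the $Z_R$ cover $F$. They increase with $R$, so one of them contains $F$.
\end{proof}

\section{Normal projective connections on surfaces}\label{sec:surfaces}
We use three standard facts about Finsler metrics \cite{BCS}. Nearby points are joined by a unique shortest path, which is a geodesic and depends continuously on its ends. A path which locally realizes distance is a geodesic. A geodesic segment with an interior point conjugate to its initial point can be shortened by an arbitrarily small deformation with fixed ends. By the Gauss lemma, the conjugate points of a Finsler metric are those of its path geometry.

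\begin{proof}[Proof of theorem~\ref{thm:surface}]
A connected surface other than the sphere and the projective plane has universal cover diffeomorphic to $\R^2$, and focusing passes to covering spaces. So suppose that $\R^2$ has a focusing path geometry.

\emph{Step 1: removing the trapped geodesics.} We construct a closed disk $L$, a compact barrier $Z$, a point $p\in L\setminus Z$, a number $\ell$, and a closed 1-form $\vartheta$ defined near the compact set $K=L\setminus\Int Z$, so that
\begin{itemize}
\item[(a)] $K$ contains no entire geodesic,
\item[(b)] every ray from $p$ reaches a conjugate point at arc length less than $\ell$, while $p$ is at distance greater than $\ell$ from $\partial L$, and
\item[(c)] either $Z$ is empty, or some loop through $p$ in $L\setminus Z$ has $\int\vartheta\ne0$.
\end{itemize}
If no entire geodesic is bounded, take $Z$ empty, $\vartheta=0$, any $p$, $\ell$ from lemma~\ref{lemma:near}(1), and $L$ large.

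Otherwise, let $F_1$ be the closure of a bounded entire geodesic. It is the projection of a compact invariant set of the flow, so is a union of entire geodesics. Choose $\ell$ by lemma~\ref{lemma:near}(1) for the closed $1$-neighborhood of $F_1$, and a disk $L$ containing the $(\ell+2)$-neighborhood of $F_1$. Let $F_2$ be the union of the entire geodesics which lie in $L$ and miss $F_1$. By lemma~\ref{lemma:near}(3), their unit tangent vectors form a closed set. So $F_2$ is compact, possibly empty, and disjoint from $F_1$. Choose $0<\epsilon<1/2$ with $3\epsilon$ less than the distance between $F_1$ and $F_2$. Apply lemma~\ref{lemma:thicken} to $F_1\cup F_2$ to get $Z$. Every entire geodesic in $L$ meets $F_1$ or lies in $F_2$, which proves (a).

Let $\vartheta$ be the angle form about a point of $F_1$. Take a compact domain with smooth boundary, which contains the closed $\epsilon$-neighborhood of $F_1$ in its interior and lies in the open $2\epsilon$-neighborhood of $F_1$. Its boundary lies in $L\setminus Z$, and $\vartheta$ has integral $2\pi$ over the boundary. So $\vartheta$ has nonzero integral over some boundary circle. Choosing $p$ on that circle gives (b) and (c).

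\emph{Step 2: a minimizing sequence.} By (a) and lemma~\ref{lemma:Finsler}, there is a Finsler metric near $K$ with the given geodesics. Write $d$ for its distance function. Let $C=\max_K|\vartheta|$. Call a piecewise smooth path in $L\setminus Z$ \emph{long} if it starts at $p$, and either ends on $\partial L$ or has
\[
\Bigl|\int\vartheta\Bigr|\ge C\ell+1.
\]
Long paths exist by (c). Let $m$ be the infimum of their Finsler lengths. We will use the following observation twice.
\begin{itemize}
\item[($*$)] If a path from $p$, in the domain of the Finsler metric, misses $Z$ and has the same endpoint and the same $\int\vartheta$ as some long path, then its Finsler length is at least $m$.
\end{itemize}
Indeed, either it stays in $L$ and is long, or its part up to the first point of $\partial L$ is long.

Take long paths $c_\nu:[0,1]\to L\setminus Z$ with constant Finsler speeds $m_\nu\to m$. After passing to a subsequence, they converge uniformly to a Lipschitz path $c$ in $K$. As $\vartheta$ is closed, $\int_{c_\nu}\vartheta\to\int_c\vartheta$. So $c$ ends on $\partial L$ or has $|\int_c\vartheta|\ge C\ell+1$. In both cases its Euclidean length exceeds $\ell$. In particular $m>0$.

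\emph{Step 3: the limit is a geodesic.} Given $t\in[0,1]$, take a small disk about $c(t)$ on which $\vartheta$ is exact. Take a neighborhood $U$ of $c(t)$, any two points of which are joined by a unique shortest path, lying in that disk. Take $s_0<s_1$ near $t$, so that $c_\nu[s_0,s_1]\subset U$ for large $\nu$. For $s_0\le s\le s_1$, let $\sigma_s$ be the shortest path from $c_\nu(s_0)$ to $c_\nu(s)$.

None of the $\sigma_s$ meets $Z$. Otherwise, since $Z$ is closed, there is a least $s$ for which $\sigma_s$ meets $Z$, and $s>s_0$. The ends of $\sigma_s$ are outside $Z$, so by lemma~\ref{lemma:cross} the paths $\sigma_{s'}$ with $s'$ slightly less than $s$ also meet $Z$, a contradiction.

Replace $c_\nu|_{[s_0,s_1]}$ by $\sigma_{s_1}$. By ($*$),
\[
m\le m_\nu-m_\nu(s_1-s_0)+d\bigl(c_\nu(s_0),c_\nu(s_1)\bigr).
\]
In the limit, $d(c(s_0),c(s_1))\ge m(s_1-s_0)$. The opposite inequality holds because $c_\nu$ has speed $m_\nu$. So $c$ locally realizes distance, and is a geodesic of Finsler speed $m$. Since the $c_\nu$ miss $Z$, lemma~\ref{lemma:cross} shows that $c[0,1)$ misses $Z$.

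\emph{Step 4: shortening.} By (b) there is a time $t_0<1$ at which $c$ is conjugate to its initial point. Pick $t_1\in(t_0,1)$. Deform $c|_{[0,t_1]}$ slightly, with fixed ends and without meeting $Z$, to a path of Finsler length less than $mt_1$. Continue this path by the straight segment from $c(t_1)$ to $c_\nu(t_1)$, and then by $c_\nu|_{[t_1,1]}$. For large $\nu$ the result misses $Z$, has the same endpoint and the same $\int\vartheta$ as $c_\nu$, and has Finsler length less than $m$. This contradicts ($*$).
\end{proof}

\begin{remark}
It is essential that geodesics are unoriented. The counterclockwise unit circles in the plane form a family with one curve tangent to each unit vector, and along each of them every point has a conjugate point.
\end{remark}

\begin{proof}[Proof of theorem~\ref{thm:main}]
Every manifold has a complete Riemannian metric, so theorem~\ref{thm:flexible}(1) covers dimensions three and higher. The round metrics on the sphere and the projective plane have complete normal projective connections, for instance by theorem~\ref{thm:criterion}. Lemma~\ref{lemma:focusing} and theorem~\ref{thm:surface} exclude all other connected surfaces.
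\end{proof}

\section{Positive Ricci curvature}\label{sec:Myers}
We can now settle the Bonnet--Myers problem for affine connections mentioned in \cite{McKay}. An affine connection is \emph{complete} if its geodesics are defined for all values of the affine parameter.

\begin{corollary}\label{cor:Myers}
Suppose that a connected surface has a complete torsion-free affine connection, and that along each nonconstant geodesic
\[
\liminf_{s\to\infty}s^2\Ric(\dot\gamma(s),\dot\gamma(s))>\frac14.
\]
Then the surface is the sphere or the real projective plane.
\end{corollary}
\begin{proof}
For $c>1/4$, the solutions of $y''+cy/s^2=0$ have arbitrarily large zeros. By Sturm comparison, so do the Jacobi vector fields. Apply theorem~\ref{thm:surface}.
\end{proof}

We have not shown that the affine connections of theorem~\ref{thm:flexible} are complete in the affine sense. The following explicit examples show that the hypothesis of corollary~\ref{cor:Myers} does not force compactness in any higher dimension.

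\begin{example}
Let $f_1,f_2,f_3$ be a basis of left invariant vector fields on the Heisenberg group, with $[f_1,f_2]=2f_3$ and $f_3$ central. Use it to identify the Lie algebra with Euclidean $\R^3$. For left invariant $v$ and $w$, let
\[
\nabla_wv=v^*\times w,\qquad v^*=(-v_1,-v_2,v_3).
\]
Checking on the basis shows that $\nabla$ is torsion-free. The velocity of a geodesic solves $\dot v=-v^*\times v$, so has constant length, and $\nabla$ is complete. For each left invariant $v$ the endomorphism $\nabla v$ is skew, so $\Div v=\tr\nabla v=0$. Hence
\[
\Ric(v,v)=\Div(\nabla_vv)-v(\Div v)-\tr\bigl((\nabla v)^2\bigr)=2|v|^2,
\]
a positive constant along each nonconstant geodesic. Products with round spheres give noncompact examples in all dimensions $n\ge5$.
\end{example}

\begin{example}
On $\R^4=\mathbb C^2$, add to the flat connection the constant symmetric tensor $S$ with
\[
S(v,v)=(\bar w^2-\bar zw,\ z^2-\bar z\bar w),\qquad v=(z,w).
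\]
Since $S(v,v)$ is perpendicular to $v$, geodesics have constant Euclidean speed, and the connection is complete. Writing $C$ for complex conjugation,
\[
2S_v=\begin{pmatrix}-wC&2\bar wC-\bar z\\2z-\bar wC&-\bar zC\end{pmatrix}.
\]
This has real trace $0$, and its square has real trace $-6|v|^2$. By \eqref{eqn:Ricci}, $\Ric(v,v)=\frac32|v|^2$.
\end{example}

\section{Conclusions}
On a surface, the equation which governs the projective parameter of a geodesic is also its Jacobi equation, and so completeness controls the topology. In higher dimensions, completeness restricts neither the topology nor the approximate course of the geodesics over bounded times.

Two questions remain beyond these methods. There is a still stronger notion of completeness, \emph{development-completeness}, which asks that every absolutely continuous path in the model can be rolled onto the manifold \cite{EM}. Our criterion relies on bounded total curvature, so it says nothing about that notion, and we do not know whether it forces compactness of a manifold with normal projective connection. We also do not know which manifolds admit complete normal conformal connections.

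\end{document}
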